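# On Surface Subgroups of SO(n,ℚ) and SL(n,𝔽ₚ[t])

Claude

*Autonomous unpublished manuscript*

**Abstract**

We realize the fundamental group of every closed hyperbolic surface as a group of rotations with rational entries, and also, for every prime $p$, as a group of matrices over $\mathbb F_p[t]$. The same holds for all virtually special groups, including the groups of closed hyperbolic 3-manifolds. As a consequence, every lattice in a $p$-adic orthogonal or symplectic group of large rank contains a surface group. In each construction the leading term of a reduced word runs a finite automaton, and so cannot cancel.

Subject Classification: 20F55, 20F65, 20G25, 22E40

## §1. Introduction

Let $\Sigma$ be a closed orientable surface of genus at least 2. We ask whether $\pi_1\Sigma$ has a faithful linear representation over a global field of positive characteristic, and whether it has one by rational rotations. In either case no archimedean place is available to make the image discrete, so all the work must be done by valuations.

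The first question goes back to Fisher, Larsen, Spatzier and Stover [FLSS], who sought free actions of $\pi_1\Sigma$ on locally finite Euclidean buildings, especially on products of trees. For $p\ge5$ they embedded $\pi_1\Sigma$ in $PGL(2)$ over a finite extension of $\mathbb F_p(x,y)$. Button [Bu1] embedded it in $SL(2,\mathbb F_p(x,y))$ for every $p$; see also [Bu2]. The representations of graph products in [BN] likewise use several variables. A candidate of Long and Reid for a discrete action on two $p$-adic trees was disproved by Brody [Br]. As for rotations, Agol [A2] embedded right-angled Artin groups in compact Lie groups by Galois conjugation, which gives irrational entries. We know of no published embedding of $\pi_1\Sigma$, in any dimension, over a global function field or in $SO(n,\mathbb Q)$. Surface subgroups are known in many lattices of real Lie groups [KM, KLM], but those constructions place a circle in a flag manifold, and $p$-adic flag varieties contain no circles.

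Our method comes from the work of Radin and Sadun on subgroups of $SO(3)$ [RS1, RS2]. They show that a word in two rotations, once it cannot be shortened by the evident relations, has a non-integral matrix entry and so is not the identity. They then treat harder groups by embedding them in groups for which this test is available. We do the same for groups generated by involutions whose only relations are commutations.

Here is the notation. Let $\Gamma$ be a finite simple graph with vertex set $S$; no vertex is adjacent to itself. The right-angled Coxeter group of $\Gamma$ is

$$W=\langle\, s\in S : s^2,\ (rs)^2 \text{ for } r,s \text{ adjacent}\,\rangle ,\tag{1}$$

and $|w|$ denotes word length in $W$. We always assume that each vertex is non-adjacent to some other vertex. This can be arranged by adding an isolated vertex, which does not change the lengths of the old elements.

A sequence $s_1,\dots,s_\ell$ in $S$ is *reduced* if no two equal terms are separated only by terms adjacent to them. In particular consecutive terms differ. A shortest word $s_\ell\cdots s_1$ for an element of $W$ is reduced, since otherwise two letters could be brought together and cancelled. The *initial set* of a sequence consists of those $s_i$ that are adjacent to all of $s_1,\dots,s_{i-1}$. It is a clique, that is, a set of pairwise adjacent vertices.

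A group $G$ is *virtually special* if it has a subgroup $H$ of finite index that embeds in a finitely generated right-angled Artin group $A$. Such an $A$ has finite index in a right-angled Coxeter group [DJ], so

$$G\supset H\subset A\subset W.\tag{2}$$

If $G$ is virtually *compact* special, then $H$ can be taken finitely generated and undistorted in $A$ [HW1], and hence in $W$. Surface groups and the groups of closed hyperbolic 3-manifolds are virtually compact special [A1]. All finitely generated Coxeter groups are virtually special [HW2].

Our results can be summarized as follows.

**Main Theorem:** *Let $G$ be virtually special. There is an integer $n$ such that, for every prime $p$:*

1. *$G$ embeds in $SL(n,\mathbb F_p[t])$.*
2. *$G$ embeds in $SO(n,\mathbb Z[1/p])$.*
3. *Every lattice in a $p$-adic simple group of type $B_r$, $C_r$ or $D_r$, with $r\ge n$, contains a copy of a finite index subgroup of $G$.*

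For infinite finitely generated $G$ neither $t$ nor $1/p$ can be dispensed with, because $SL(n,\overline{\mathbb F}_p)$ is locally finite and $SO(n,\mathbb Z)$ is finite. Part 1 is proved in §2 (Theorems 1 and 2), and parts 2 and 3 in §3 (Theorems 3–5).

Let $k$ be a field with a non-archimedean absolute value, and write $\|M\|$ for the largest absolute value of an entry of a matrix or vector $M$. A representation $\rho$ of a finitely generated group is *undistorted* if $\log\|\rho(g)\|\ge c|g|-C$ for some constants $c>0$ and $C$. When $k$ is local and $\rho$ takes values in $SL(n,k)$, the Cartan decomposition shows that this is the same as saying that orbits are quasi-isometrically embedded in the Bruhat–Tits building.

All five theorems rest on the following substitute for the Foundation Lemma of [RS2].

**Leading Term Lemma:** *Let $\theta\in k$ with $|\theta|>1$. Suppose that square matrices $N_s$, $s\in S$, satisfy $\|N_s\|\le1$ and*

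$$\|N_{s_\ell}\cdots N_{s_1}\|=1\quad\text{for every reduced sequence } s_1,\dots,s_\ell.\tag{3}$$

*If $s_1,\dots,s_\ell$ is reduced and $\|A_i-\theta N_{s_i}\|<|\theta|$ for each $i$, then $\|A_\ell\cdots A_1\|=|\theta|^\ell$. In particular, if a representation $\rho$ of $W$ satisfies*

$$\|\rho(s)-\theta N_s\|<|\theta|\quad\text{for all } s\in S,\tag{4}$$

*then $\|\rho(w)\|=|\theta|^{|w|}$ for all $w\in W$.*

Proof: Write $A_i=\theta N_{s_i}+E_i$ and expand the product. The term containing no $E_i$ has norm $|\theta|^\ell$, by (3). Every other term has smaller norm, and the ultrametric inequality gives the result. ∎

Two extensions let us move down and up by finite index.

**Extension 1:** *Suppose that (3) and (4) hold, and let $H$ have finite index in $W$. Every representation $\sigma$ of $H$ sufficiently close to $\rho|_H$ satisfies $\|\sigma(h)\|=|\theta|^{|h|}$ for all $h\in H$.*

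Proof: Choose representatives $c$ of the cosets $cH$, with $1$ representing $H$. For $s\in S$ write $sc=c'h(s,c)$, where $c'$ is a representative and $h(s,c)\in H$. Put

$$A(s,c)=\rho(c')\,\sigma(h(s,c))\,\rho(c)^{-1}.\tag{5}$$

If $\sigma=\rho|_H$ this equals $\rho(s)$. There are finitely many pairs $(s,c)$, so for $\sigma$ close to $\rho|_H$ we have $\|A(s,c)-\theta N_s\|<|\theta|$ for all of them.

Let $s_\ell\cdots s_1$ be a shortest word for $h\in H$, and let $c_i$ represent $s_i\cdots s_1H$. Since $c_0=c_\ell=1$, the product $A(s_\ell,c_{\ell-1})\cdots A(s_1,c_0)$ telescopes to $\sigma(h)$. The Lemma now applies. ∎

**Extension 2:** *Let $R$ be a subring of $k$, and let $\rho:W\to GL(d,R)$ satisfy $\|\rho(w)\|\ge b^{|w|}$ for some $b>1$. Suppose that $H\subset W$ is a subgroup of finite index $j$ in a group $G$. Then $G$ embeds in $SL(dj+1,R)$, and in $SO(dj+1,R)$ if $\rho$ is orthogonal. Only finitely many elements of the image have norm below any given bound. If $H$ is finitely generated and undistorted in $W$, the embedding is undistorted.*

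Proof: Induce $\rho|_H$ to $G$. The resulting matrices have exactly one nonzero block in each block row and block column, and these blocks lie in $\rho(H)$. So they have entries in $R$, and are orthogonal if $\rho$ is. Their determinants are $\pm1$, because $W$ is generated by involutions. We append the determinant as a $1\times1$ block.

Write $g=ch$, with $c$ one of $j$ fixed coset representatives (including $1$) and $h\in H$. The first block column of the matrix of $g$ contains $\rho(h)$, in the row of $c$. This matrix therefore determines $g$, and its norm is at least $b^{|h|}$, with $|h|$ measured in $W$. All the assertions follow. ∎

The task is thus to find matrices with property (3) that are the leading terms of a representation. The difficulty is that an entry of a matrix product is a sum over paths, and even a positive number of paths may vanish modulo $p$. We arrange that there is only one path, by letting the $N_s$ be the transition matrices of a deterministic automaton that accepts the reduced sequences. We use two such automata. The first is small. The second assigns disjoint memory to commuting generators, which is what allows the matrices to be orthogonal.

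Several ingredients have appeared elsewhere. The first automaton is the usual one for geodesics in graph products (see [LMW]), and formula (8) below has the shape of a $W$-graph representation [KL]. Krammer [Kr] also detects normal forms through leading terms, using positivity over $\mathbb R$. Producing prescribed commutations by acting on disjoint tensor factors is the device of [CC].

## §2. Subgroups of $SL(n,\mathbb F_p[t])$.

We begin with $W$ itself.

**Theorem 1:** *Let $d$ be the number of nonempty cliques of $\Gamma$. There is a representation $\rho_t:W\to GL(d,\mathbb Z[t])$ with the following properties.*

1. *If $k$ is a field with a non-archimedean absolute value, $\theta\in k$ and $|\theta|>1$, then the specialization $\rho_\theta$ satisfies $\|\rho_\theta(w)\|=|\theta|^{|w|}$.*
2. *Modulo any prime $p$, the largest degree of an entry of $\rho_t(w)$ is exactly $|w|$.*

Proof: Take a basis $e_U$ indexed by the nonempty cliques $U$. For $s\notin U$ define the clique

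$$s\cdot U=\{s\}\cup\{u\in U: u\text{ is adjacent to }s\}.\tag{6}$$

Define matrices $D_s$ and $N_s$ by

$$\begin{aligned}D_se_U&=-e_U,& N_se_U&=0&&\text{if } s\in U,\\ D_se_U&=e_U,& N_se_U&=e_{s\cdot U}&&\text{if } s\notin U,\end{aligned}\tag{7}$$

and put

$$\rho_t(s)=D_s+tN_s.\tag{8}$$

We check the relations (1). From (7) we have $D_s^2=1$, $N_s^2=0$, $D_sN_s=-N_s$ and $N_sD_s=N_s$. Hence $\rho_t(s)^2=1$.

Now let $r$ and $s$ be adjacent. The diagonal matrices $D_r$ and $D_s$ commute. Since $r\in s\cdot U$ exactly when $r\in U$, the matrix $D_r$ commutes with $N_s$, and symmetrically $D_s$ commutes with $N_r$. The vector $N_rN_se_U$ is zero if $U$ contains $r$ or $s$. Otherwise it is the basis vector of the clique consisting of $r$, $s$ and the members of $U$ adjacent to both. This description is symmetric in $r$ and $s$, so $N_r$ and $N_s$ commute. Thus $\rho_t(r)$ and $\rho_t(s)$ commute.

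Next we prove (3). Let $s_1,\dots,s_\ell$ be reduced. Its initial set is a clique and $\Gamma$ is not complete, so we may choose $s_0$ outside the initial set. Then $s_0,s_1,\dots,s_\ell$ is reduced. Put $U_0=\{s_0\}$ and $U_i=s_i\cdot U_{i-1}$.

We must see that these are defined, that is, that $s_{i+1}\notin U_i$. By (6) and induction, each member of $U_i$ is a term $s_j$, with $j\le i$, that is adjacent to all of $s_{j+1},\dots,s_i$. Since the sequence is reduced, no such term equals $s_{i+1}$. Therefore

$$N_{s_\ell}\cdots N_{s_1}e_{U_0}=e_{U_\ell}.\tag{9}$$

The product is an integer matrix with an entry equal to 1, so its norm in $k$ is 1.

Finally $\|\rho_\theta(s)-\theta N_s\|=1<|\theta|$, and the Leading Term Lemma gives part 1. Part 2 is the case $k=\mathbb F_p(t)$, $\theta=t$, with absolute value $|f|=p^{\deg f}$. ∎

**Theorem 2:** *Let $G$ be virtually special. There is an $n$ for which the following hold.*

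1. *$G$ embeds in $SL(n,\mathbb F_p[t])$ for every prime $p$, and in $SL(n,K)$ for every field $K$ that is not algebraic over a finite field.*
2. *$G$ embeds discretely in $SL(n,k)$ for every non-archimedean local field $k$. If $G$ is virtually compact special, the embedding is undistorted.*
3. *For $G=\pi_1\Sigma$ we may take $n=10$. Moreover the faithful undistorted representations contain a nonempty open subset of ${\rm Hom}(\pi_1\Sigma,SL(10,k))$.*

Proof: Apply Extension 2 to the chain (2) and the representation $\rho_\theta$. For part 1 use $\theta=t\in\mathbb F_p[t]$, or, in characteristic zero, $\theta=1/2\in\mathbb Q$ with the 2-adic absolute value. Any field $K$ as in the statement contains $\mathbb Q$ or some $\mathbb F_p(t)$. For part 2 use any $\theta\in k$ with $|\theta|>1$.

For part 3 let $\Gamma$ be the 5-cycle. Then $W$ is generated by the reflections in the sides of a right-angled hyperbolic pentagon, and it contains the fundamental group of every closed hyperbolic surface with finite index [Sco]. There are ten nonempty cliques, and each vertex lies in three of them. The matrix (8) is block triangular, with diagonal $D_s$, so its determinant is $-1$. Elements of $\pi_1\Sigma$ preserve orientation and so have even length. Hence $\rho_t(\pi_1\Sigma)\subset SL(10,\mathbb Z[t])$. Theorem 1 and Extension 1 give the rest. ∎

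## §3. Subgroups of $SO(n)$ and of $p$-adic lattices.

The matrices (8) are not orthogonal. An orthogonal involution is symmetric, so a term $\theta N_s$ must be accompanied by a term in $N_s^T$. In the clique automaton $N_s^T$ need not commute with $N_r$ for adjacent $r$ and $s$, because both may erase the same vertex. This is the reason for the second automaton.

With lattices in mind, we work over a totally real number field $K$ with a chosen finite place $v$. Let $R$ be the ring of elements of $K$ that are integral at all other finite places. Absolute values and norms refer to $v$, and $k$ is an algebraic closure of $K_v$. The basic case is $K=\mathbb Q$ and $R=\mathbb Z[1/p]$. A *unit vector* is a vector $u$ with $u^Tu=1$.

**Unit Vector Lemma:** *For each $m\ge1$ there are a number $\beta>1$ and*

1. *a unit vector in $R^{5^m}$ of norm $\beta$, at least $2^m$ of whose coordinates have absolute value $\beta$;*
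2. *a matrix $\tau\in O(5,R)$ with an eigenvalue $\lambda\in k$ such that $|\lambda|>\beta$.*

Proof: First, $R^5$ contains unit vectors of arbitrarily large norm. For $K=\mathbb Q$ take $p^{-a}(1,b_1,b_2,b_3,b_4)$, where $p^{2a}-1=\sum b_i^2$ by Lagrange's theorem. In general, a sum of five squares is isotropic over $K_v$, so $SO(5,K_v)$ is not compact. Since $SO(5)$ is compact at every archimedean place, $SO(5,R)$ is a lattice in $SO(5,K_v)$ [Bo]. It is therefore unbounded, and we may use columns of its elements.

Choose a unit vector $u\in R^5$ with $\|u\|>1$. As $\sum u_i^2=1$, the largest absolute value is attained by at least two coordinates. The tensor power $u^{\otimes m}$ then satisfies part 1, with $\beta=\|u\|^m$.

Now choose a unit vector $y\in R^5$ with $|4y_1^2|>\beta$, and let $\tau=(1-2e_1e_1^T)(1-2yy^T)$. Its characteristic polynomial is

$$(X-1)^3\big(X^2-(4y_1^2-2)X+1\big).\tag{10}$$

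The quadratic factor has a root of absolute value $|4y_1^2-2|>\beta$. ∎

**Theorem 3:** *There is an integer $d$, depending only on $\Gamma$, such that for every $K$ and $v$ there is a representation $\rho:W\to O(d,R)$ with $\|\rho(w)\|\ge b^{|w|}$ for some $b>1$.*

Proof: Let $P$ be the set of pairs $\{r,s\}$ of distinct non-adjacent vertices. Let $m_s\ge1$ be the number of such pairs containing $s$. Put $m=\max m_s$ and $L=5^m$, and take $\beta$, $\tau$ and $\lambda$ from the Unit Vector Lemma.

We use one register for each $e\in P$, holding an element $x_e\in e$, and one register for each $s\in S$, holding a number $x_s\in\{0,\dots,L\}$. The first kind records which member of a pair acted last. The second kind only provides room for completing a unit vector. A *state* $x$ assigns values to all registers. Let $V$ be the free $R$-module with the states as orthonormal basis. It is a tensor product with one factor for each register.

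The registers *of $s$* are $x_s$ and the $x_e$ with $s\in e$. An assignment of values to these is a *local state at $s$*. Adjacent vertices have no register in common.

Let $\psi_s$ be the local state with $x_s=0$ and $x_e=s$ for all $e\ni s$. Call the other $2^{m_s}-1$ local states with $x_s=0$ *open*. We form a unit vector $\phi_s$ in the span of the local states by distributing the coordinates of the vector in part 1 of the Lemma. Each open state receives a coordinate of absolute value $\beta$. The remaining coordinates go to distinct local states with $x_s\ne0$, of which there are at least $L$. All other coefficients are zero. Thus $\phi_s$ and $\psi_s$ are orthonormal, and $\|\phi_s\|=\beta$.

Let $M_s$ act on $V$ as $\psi_s\phi_s^T$ on the registers of $s$, and as the identity on the others. Then $M_s^2=0$, while $M_sM_s^T$ and $M_s^TM_s$ are the orthogonal projections given by $\psi_s\psi_s^T$ and $\phi_s\phi_s^T$. On $V\otimes R^5$ define

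$$\rho(s)=M_s\otimes\tau+M_s^T\otimes\tau^{-1}+\big(1-M_sM_s^T-M_s^TM_s\big)\otimes1 .\tag{11}$$

This matrix is symmetric, since $\tau^T=\tau^{-1}$. It exchanges $\phi_s\otimes z$ with $\psi_s\otimes\tau z$ and fixes the orthogonal complement of these vectors. So it is an orthogonal involution with entries in $R$.

If $r$ and $s$ are adjacent, then $M_r$ and $M_r^T$ commute with $M_s$ and $M_s^T$. The powers of $\tau$ commute with each other, so $\rho(r)$ commutes with $\rho(s)$. We have obtained a representation $W\to O(d,R)$, with $d=5\cdot2^{|P|}(L+1)^{|S|}$.

Let $z\in k^5$ be an eigenvector of $\tau$ with eigenvalue $\lambda$ and $\|z\|=1$. The subspace $(V\otimes_Rk)\otimes z$ is invariant, and on it $\rho(s)$ acts by

$$\rho'(s)=\lambda M_s+\lambda^{-1}M_s^T+1-M_sM_s^T-M_s^TM_s.\tag{12}$$

Since $\|\xi\otimes z\|=\|\xi\|$ for every vector $\xi$, we have $\|\rho(w)\|\ge\|\rho'(w)\|$.

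Choose $\mu\in K$ with $|\mu|=\beta$, and set $N_s=\mu^{-1}M_s$ and $\theta=\lambda\mu$. Then $\|N_s\|=1$, and (12) gives

$$\|\rho'(s)-\theta N_s\|\le\beta^2<|\theta|.\tag{13}$$

This is (4). It remains to prove (3).

Suppose that the local state of $x$ at $s$ is open. Then $N_s$ sends $x$ to a scalar of absolute value 1 times a single state, obtained from $x$ by setting $x_e=s$ for all $e\ni s$.

Let $s_1,\dots,s_\ell$ be reduced, with initial set $I$. A pair $e\in P$ contains at most one member of the clique $I$. So we can choose a starting state with every $x_s=0$ and every $x_e\notin I$. Apply $N_{s_1},N_{s_2},\dots$ in turn. We claim that, at step $i$, the local state at $s=s_i$ is open. If this holds for the earlier steps, the current vector is a multiple of one state and $x_s$ is still 0. There are two cases.

If all earlier terms are adjacent to $s$, then $s\in I$ and no register of $s$ has been changed. There is at least one pair $e\ni s$, and $x_e\ne s$.

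Otherwise let $r$ be the last earlier term that is not adjacent to $s$. Since the sequence is reduced, $r\ne s$. That term set $x_{\{r,s\}}=r$. All terms since then are adjacent to $s$, so none of them is $r$ or $s$, and this register has not changed.

In both cases the local state is open. So $N_{s_\ell}\cdots N_{s_1}$ sends the starting state to a multiple of a state by a scalar of absolute value 1. This proves (3), and the Leading Term Lemma gives $\|\rho'(w)\|=|\theta|^{|w|}$. ∎

**Theorem 4:**

1. *If $G$ is virtually special, there is an $n$ such that $G$ embeds in $SO(n,R)$ for every $K$ and $v$. In particular $G$ embeds in $SO(n,\mathbb Z[1/p])$ for every prime $p$. If $G$ is virtually compact special, the embedding is undistorted at $v$.*
2. *The fundamental group of every closed hyperbolic surface embeds in $SO(64,\mathbb Z[1/13])$.*

Proof: Part 1 follows from Theorem 3 and Extension 2.

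For part 2 let $\Gamma$ be the 5-cycle and $R=\mathbb Z[1/13]$. There are five pairs in $P$, and three open states at each vertex. We can omit the registers $x_s$ and take

$$\phi_s=\frac1{13}(3,4,12),\qquad \tau=\left[\frac1{13}\begin{pmatrix}5&-12\\12&5\end{pmatrix}\right]^2,\tag{14}$$

where the coordinates of $\phi_s$ refer to the three open states. Here $\beta=13$. The matrix in brackets has trace $10/13$ and determinant 1, so $\tau$ has an eigenvalue of 13-adic absolute value $13^2>\beta$. The proof of Theorem 3 now applies with $R^2$ in place of $R^5$, in dimension $2^5\cdot2=64$. Each $\rho(s)$ ignores three registers, so it is a direct sum of eight equal orthogonal blocks and has determinant 1. The surface groups lie in $W$, as in Theorem 2. ∎

The dimension in Theorem 4 does not depend on $K$ or $v$. This lets us treat all lattices at once.

**Theorem 5:** *Let $G$ be virtually special. There is an $N$ with the following property. Let $F$ be a finite extension of some $\mathbb Q_p$, and let $\mathbf G$ be an absolutely almost simple $F$-group of type $B_r$, $C_r$ or $D_r$, with $r\ge N$. Then every lattice in $\mathbf G(F)$ contains a copy of a finite index subgroup of $G$. In particular, for large $r$, every such lattice contains the fundamental group of a closed hyperbolic surface.*

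Proof: We use three known results.

(a) *Arithmeticity* [M, Chapter IX]. Let $\Lambda$ be a lattice in $\mathbf G(F)$, where $\mathbf G$ has $F$-rank at least 2. There are a number field $K$, a finite place $v$, and an absolutely almost simple $K$-group $\mathbf H$ of the same type as $\mathbf G$, compact at every archimedean place, such that $\Lambda$ and $\mathbf H(R)$ have isomorphic subgroups of finite index. The group $\mathbf H$ may be replaced by any isogenous group. Compactness forces $K$ to be totally real.

(b) *Classification* [PR, §2.3]. For $r\ge5$, such an $\mathbf H$ is isogenous to the special isometry group of a nondegenerate form $h$ in at least $r$ variables. This form is either quadratic over $K$, or hermitian or skew-hermitian over a quaternion division algebra with its standard involution. Split symplectic groups are excluded by compactness.

(c) *The Hasse principle for representation* [Sch, Chapters 6 and 10]. A form of one of these kinds, in at least four variables, represents a nonzero symmetric (or, in the skew-hermitian case, skew) element $\alpha$ over $K$ provided it does so at every real place. There is no obstruction at the finite places in this dimension.

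Take $n$ from part 1 of Theorem 4, and put $N=n+7$. For $r\ge N$ the $F$-rank is at least 2, so (a) and (b) apply. We take $\mathbf H$ to be the special isometry group of $h$.

Diagonalize $h$, and let $\alpha$ be the first diagonal entry. Compactness says that $h$ is definite at every real place. In the skew-hermitian case this means that the quaternion algebra splits there and that the associated quadratic form is definite. Every nonzero subform of $h$ therefore has the same sign as $\langle\alpha\rangle$, and represents $\alpha$, at each real place. By (c) we can keep splitting off copies of $\langle\alpha\rangle$ as long as four variables remain. Since $r-3\ge n$,

$$h\cong\underbrace{\langle\alpha,\dots,\alpha\rangle}_{n}\perp h'.\tag{15}$$

An orthogonal matrix with entries in the central field $K$ preserves the first summand. This gives an embedding of $K$-groups $SO(n)\to\mathbf H$, which carries a finite index subgroup of $SO(n,R)$ into $\mathbf H(R)$. By Theorem 4 the group $G$ embeds in $SO(n,R)$. So a finite index subgroup of $G$ embeds in $\mathbf H(R)$, and by (a) a further one embeds in $\Lambda$. For the last assertion take $G=\pi_1\Sigma$. ∎

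## §4. Conclusions and Remarks

A denominator that grows with every letter proves that a word is nontrivial. We have seen that this test, first used for two rotations of 3-space, can be made to work for every right-angled Coxeter group, once the dimension is large enough to store the state of an automaton. The chain (2) then carries it to all virtually special groups.

As an application, let $M$ be a closed hyperbolic 3-manifold and $p$ any prime. By Theorem 4, $\pi_1M$ is an undistorted subgroup of the cocompact lattice $SO(n,\mathbb Z[1/p])$ in $SO(n,\mathbb Q_p)$. It is torsion-free and discrete, so it acts freely on the Bruhat–Tits building of that group, and its orbits are quasi-isometric copies of hyperbolic 3-space. The same matrices are also rotations of $\mathbb R^n$ with rational entries.

Part 3 of Theorem 2 may look surprising. Over $\mathbb R$, the usual source of open sets of undistorted representations is the Anosov property. Our surface groups cannot have it, since a boundary map would embed a circle in a totally disconnected flag variety. Their stability comes from the ultrametric inequality alone.

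We have not reached the smallest dimensions. Nothing here decides whether $SO(3,\mathbb Q)$, or $PGL(2)$ over a global function field, contains a surface group. Theorem 5 also leaves out type $A$, where a lattice may come from a division algebra and the orthogonal subgroup supplied by (15) is not available.
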